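\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\mean}{mean}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Quasi-isometries without coarse differentiation:\\
a counting proof of rigidity for Sol and lamplighter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statements of results}

This paper gives a short proof of the rigidity theorems of Eskin,
Fisher and Whyte \cite{EFW1,EFW2} for $\Sol$ and the lamplighter
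groups. Their proof begins by differentiating a quasi-isometry at a
well chosen scale. We begin with an inequality for finite sets: on
any finite set, the height differs from the logarithm of a counting
function by a function whose variation is controlled by the boundary
of the set. This inequality applies directly to the image of every
large box, so there is no scale to choose and there are no local
approximations to fit together.

We take $\Sol$ to be $\R^3$ with the product
$$(x,y,z)(x',y',z')=(x+e^zx',\;y+e^{-z}y',\;z+z')$$
and the left invariant metric $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. The three
theorems below are Theorems 1.1--1.3 of \cite{EFW2}. The first was
conjectured by Farb and Mosher \cite{FM3}.

\begin{theorem}\label{thm:sol}
Every finitely generated group quasi-isometric to $\Sol$ has a
subgroup of finite index isomorphic to a lattice in $\Sol$.
\end{theorem}

For a nontrivial finite group $F$, the lamplighter group is
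$F\wr\Z=(\bigoplus_{\Z}F)\rtimes\Z$.

\begin{theorem}\label{thm:classification}
There is a quasi-isometry from $F\wr\Z$ to $F'\wr\Z$ exactly when the
orders of $F$ and $F'$ are powers of a common integer.
\end{theorem}

The Diestel--Leader graph $\DL(m,m)$ consists of the pairs of vertices
of an $(m+1)$-regular tree on which a fixed Busemann function takes
opposite values. Two pairs are adjacent if they are adjacent in both
coordinates. When $F$ has order $m$, this is a Cayley graph of
$F\wr\Z$, as observed by M\"oller and Neumann; see \cite{Wo}.

\begin{theorem}\label{thm:lamplighter}
If a finitely generated group $\G$ is quasi-isometric to $F\wr\Z$, then
a subgroup of finite index in $\G$ acts properly and cocompactly by
isometries on some $\DL(d,d)$, where $d$ and the order of $F$ are
powers of a common integer.
\end{theorem}

\section{Earlier proofs and what needs to be done}

\head{Remark:} By a \emph{model space} $X$ we mean $\Sol$ or
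$\DL(m,m)$. Its points are described by triples $(x,y,z)$ with $x,y$
in $K=\R$ or $K=\Q_m$ respectively, and with \emph{height} $z\in\R$.
An edge of $\DL(m,m)$ changes the height by $\log m$. The \emph{flip}
is the isometry $(x,y,z)\mapsto(y,x,-z)$. Details are in
\S\ref{sec:prelim}. Constants, including those implicit in $O(\cdot)$
and $\asymp$, depend only on the model spaces and on the constants
$(\kappa,C)$ of the quasi-isometry, whose image is assumed to be
$C$-dense.

\medskip
The substance of the rigidity theorems is the following description of
all quasi-isometries.

\begin{theorem}\label{thm:main}
Let $\phi:X\to X'$ be a $(\kappa,C)$ quasi-isometry of model spaces.
After composing $\phi$ with the flip if necessary, there are $c\in\R$
and bijections $f,g:K\to K'$ such that, for all $x,x',y,y'\in K$ and
$z\in\R$,
\begin{itemize}
\item[\rm(i)] $d\big(\phi(x,y,z),\,(f(x),g(y),z+c)\big)=O(1)$;
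\item[\rm(ii)] $|f(x)-f(x')|\asymp e^{c}|x-x'|$ and
$|g(y)-g(y')|\asymp e^{-c}|y-y'|$.
\end{itemize}
\end{theorem}

A map $(x,y,z)\mapsto(f(x),g(y),z+c)$ given by bijections satisfying
(ii) is called \emph{standard}. Eskin, Fisher and Whyte reach
Theorem~\ref{thm:main} through an approximate version on boxes,
\cite[Theorem 2.1]{EFW2}, which is the main result of that paper. We
prove Theorem~\ref{thm:main} directly and recover their statement in a
stronger form. In their notation, $X(n)$ is $\DL(n,n)$ or $\R^3$ with
the metric $e^{-2nz}dx^2+e^{2nz}dy^2+dz^2$, and height is measured by
arc length along vertical geodesics.

\begin{corollary}\label{cor:boxes}
For every $(\kappa,C)$ quasi-isometry $\phi:X(n)\to X(n')$ there is a
map $\hat\phi$, taking height $z$ to height $q(z)$, such that
\begin{itemize}
\item[\rm(i)] $d(\phi,\hat\phi)=O(1)$ on all of $X(n)$;
\item[\rm(ii)] $q$ is affine and its slope has absolute value in
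$[1/\kappa,\kappa]$;
\item[\rm(iii)] the image under $\phi$ of every vertical geodesic stays
within $O(1)$ of a vertical geodesic traversed at constant nonzero
speed.
\end{itemize}
\end{corollary}

The statement in \cite{EFW2} asks for (i) only on a subset $U$ of
relative measure $1-\delta$ in a box of size $L>L_0$. It allows errors
$O(\delta L)$, and in place of (iii) it asks that most vertical
geodesics have weakly monotone images. It follows from the corollary
with $U$ the whole box and $L_0=1/\delta$.

\head{Earlier proofs:} The original proof has three parts. Coarse
differentiation \cite[\S4]{EFW1} approximates $\phi$ by product maps on
most small boxes in a tiling of a large one. The paper \cite{EFW2}
aligns these maps, using an auxiliary graph attached to a horocycle,
repeated covering arguments, and lemmas on circuits and trapping.
Finally \cite[\S6]{EFW1} passes from most points to all points, and
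then from sublinear to bounded error. Peng \cite{P} and Ferragut
\cite{Fe} extended the method to other spaces.

The recent preprint \cite{O} proves that self quasi-isometries of any
simply connected unimodular real-triangulable Lie group are affine on
heights up to bounded error. This includes $\Sol$, though not the
Diestel--Leader graphs. There, slopes are obtained from invariant
measures on a space of quasi-isometries, following Shalom \cite{Sh},
and from a vanishing theorem for reduced cohomology \cite{CT}. The
slopes are identified by a volume comparison and a coupling with the
inverse map. A study of limiting height profiles then gives a sublinear
estimate, which is afterwards improved to a bounded one.

\head{Remarks on the proof:} Consider a random vertical geodesic
crossing a box of height $\ell$, and the range of heights along its
image.
\begin{enumerate}
\item With high probability this range has length at most
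$\ell+O(\sqrt\ell)$, by the inequality for finite sets
(Lemmas~\ref{lem:fiber} and~\ref{lem:upper}).
\item With high probability it has length at least $\ell-O(\sqrt\ell)$,
because paths with a smaller range reach too few points
(Lemma~\ref{lem:lower}).
\item Together these show that most pairs of points in the top of the
box are mapped close to a horocycle (Proposition~\ref{prop:pairs}). The
exceptional probability is summable over boxes of sizes $j^4$, so we
can follow a single pair of vertical rays through all these scales.
This gives bounded error at every point in one step
(Proposition~\ref{prop:levels}).
\end{enumerate}
The proof of Theorem~\ref{thm:main} quotes no outside result, and it is
the same for $\Sol$ and for $\DL(m,m)$. It does use that boxes are
F\o lner sets, so it says nothing about the non-unimodular spaces of
\cite{EFW1}.

As far as we know, the first step is new. It replaces both coarse
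differentiation and the ergodic and cohomological arguments. The count
in the second step, and its use to prevent folding, appear in much
greater generality in \cite{O}. Boxes come from \cite{EFW1}, as does
the idea of comparing scales by means of diverging vertical geodesics
\cite[\S6.1]{EFW1}; Lemma~\ref{lem:stable} is a variant of their
quadrilateral lemma \cite[Lemma 3.1]{EFW1}. The passage from height
respecting maps to standard maps in \S\ref{sec:complete} is well known;
compare \cite{FM1} and \cite[\S4.3]{EFW2}. The deductions of the
rigidity theorems are also known. We give short proofs of them, with
their sources, in \S\ref{sec:groups}.

\head{Recommendation to the reader:} On a first reading, take
$X=X'=\DL(2,2)$. The graph we use for $\Sol$ differs from it only by
some horizontal edges.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Discretizing $\Sol$}

\head{Cells.} Let $\Q_m$ be the set of formal sums
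$\sum_{i\ge i_0}a_im^i$ with $0\le a_i<m$. Put $|x-x'|=m^{-i}$ if $i$ is
the first index at which the digits of $x$ and $x'$ differ. A
\emph{cell} in $K=\Q_m$ is a closed ball of positive radius. A cell in
$K=\R$ is a dyadic interval $[a2^k,(a+1)2^k)$, and in this case we set
$m=2$. In both cases we put $\lambda=\log m$.

A cell $I$ of diameter $|I|$ is the disjoint union of $m$ cells of
diameter $|I|/m$, its \emph{children}. There is a measure $\mu$ on $K$
with $\mu(I)=|I|$ for every cell. Two cells are \emph{neighbors} if
they are equal, if one is a child of the other, or if $K=\R$ and they
have equal length and a common endpoint. A cell has at most $m+4$
neighbors. Two cells of diameter $r$ that contain points at distance at
most $r$ are neighbors.

\head{The graph.} The vertices are the pairs of cells $p=(I,J)$ with
$|I||J|=1$. Distinct vertices $(I,J)$ and $(I',J')$ are adjacent if
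$I,I'$ are neighbors and $J,J'$ are neighbors. The degrees are bounded.
The height is $h(I,J)=\log|I|\in\lambda\Z$, and the flip is
$(I,J)\mapsto(J,I)$. The vertices with a given $J$ form an
\emph{$x$-horocycle}, and those with a given $I$ form a
\emph{$y$-horocycle}. We write $[x,y,z]$ for the vertex $p=(I,J)$ such
that
\begin{equation}\label{eq:tile}
(x,y,z)\in I\times J\times[h(p),h(p)+\lambda).
\end{equation}

For $K=\Q_m$ the cells form a tree, and the graph is $\DL(m,m)$. For
$K=\R$ the sets in (\ref{eq:tile}) partition $\Sol$ into left
translates of one bounded set, and adjacent vertices give sets whose
closures meet. Conversely, points at distance at most $1$ in $\Sol$
give vertices at bounded distance, by Lemma~\ref{lem:distance}(b)
below. Hence $(x,y,z)\mapsto[x,y,z]$ is a quasi-isometry from $\Sol$ to
the graph. It therefore suffices to prove Theorem~\ref{thm:main} for
the graphs, and from now on $X$ and $X'$ denote their vertex sets.

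For a finite set of vertices $E$, we write $\#E$ for its cardinality
and $\partial E$ for the set of vertices of $E$ adjacent to a vertex
outside $E$.

\subsection{Distances}

Fix a point in each cell, and for $p=(I,J)$ let $x(p)\in I$ and
$y(p)\in J$ be the chosen points. With $\log^+t=\log\max(t,1)$, put
$$\xi(p,p')=\log^+\big(e^{-h(p)}|x(p)-x(p')|\big),\qquad
\eta(p,p')=\log^+\big(e^{h(p)}|y(p)-y(p')|\big).$$

\begin{lemma}\label{lem:distance}
The following hold uniformly, whichever points of the cells are used.
\begin{itemize}
\item[\rm(a)] If $p$ and $p'$ are joined by a path with $n$ vertices,
all with heights in $[z_-,z_+]$, then $|x(p)-x(p')|\le ne^{z_+}$ and
$|y(p)-y(p')|\le ne^{-z_-}$.
\item[\rm(b)] $1+d(p,p')\asymp 1+|h(p)-h(p')|+\xi(p,p')+\eta(p,p')$.
\end{itemize}
\end{lemma}

\head{Proof.} The closures of neighboring cells meet, which gives (a).
Applying (a) to a geodesic bounds the right side of (b) by a multiple
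of the left. For the other inequality, go up from $p$ along
$[x(p),y(p),\cdot\,]$ to the first level at or above $h(p)+\xi(p,p')$.
There we can replace $x(p)$ by $x(p')$ in at most one step. Go down to
the first level at or below $h(p)-\eta(p,p')$ and replace $y(p)$ by
$y(p')$ in the same way. Then move vertically to $p'$. \qed

\medskip
By (b), standard maps are quasi-isometries. Letting $z\to\pm\infty$ in
(b) also shows that two standard maps at finite distance from each
other have the same $f$ and $g$.

\subsection{Boxes and forks}

Let $I,J$ be cells with $|I||J|=m^L$, where $L\ge1$. The \emph{box}
$B=B(I,J)$ of \emph{size} $L$ consists of the vertices $(I',J')$ with
$I'\subset I$ and $J'\subset J$. It has levels $t=0,\dots,L$, numbered
from bottom to top. On level $t$ there are $m^{L-t}$ choices of $I'$
and $m^t$ choices of $J'$. A vertex on a level $0<t<L$ lies in
$\partial B$ only if $K=\R$ and $I'$ or $J'$ is at an end of $I$ or
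$J$. There are at most $2(2^t+2^{L-t})$ such vertices. Thus
\begin{equation}\label{eq:box}
\#B=(L+1)m^L,\qquad \#\partial B=O(m^L).
\end{equation}

A \emph{vertical segment} of $B$ is a path $\gamma(0),\dots,\gamma(L)$
from its bottom to its top. There is exactly one from each bottom
vertex to each top vertex. A \emph{fork} is an ordered pair
$(\gamma_1,\gamma_2)$ of vertical segments with
$\gamma_1(0)=\gamma_2(0)$. Its \emph{tips} are $\gamma_1(L)$ and
$\gamma_2(L)$.

Random objects are always chosen uniformly. The tips of a random fork
are independent random vertices of the top, and each $\gamma_i$ is a
random vertical segment. One obtains a random vertical segment $\gamma$
by following $[x,y,\cdot\,]$ for a random $(x,y)\in I\times J$. This
shows two things. First, $\gamma$ contains any given edge with
probability at most $m^{-L}$. Second, for $s<t$ the restriction
$\gamma|_{[s,t]}$ is a vertical segment of a unique box of size $t-s$,
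and conditionally on that box it is a random one.

\section{The image of a box}

\subsection{Heights on a finite set}

The following lemma is the key to the proof. Its content is that the
values of $w$ lie in an interval of length $\log\#E$, with no
multiplicative constant.

\begin{lemma}\label{lem:fiber}
For every finite nonempty set $E$ of vertices of a model space there is
a function $w:E\to[0,\log\#E]$ such that
$$\sum_{pp'}\big|(h-w)(p)-(h-w)(p')\big|=O(\#\partial E),$$
where the sum is over the edges with both ends in $E$.
\end{lemma}

\head{Proof.} For a cell $I$, let $n(I)$ and $b(I)$ be the numbers of
vertices of $E$ and of $\partial E$ on the $y$-horocycle given by $I$.
Define $w(I,J)=\log n(I)$. Let $E_I\subset K$ be the union of the cells
$J$ with $(I,J)\in E$, and put
$$M(I)=\mu(E_I)=n(I)/|I|.$$
Then $(h-w)(I,J)=-\log M(I)$.

Let $I,I'$ be neighbors with $M(I)\ge M(I')>0$. If
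$y\in E_I\setminus E_{I'}$, consider the vertices $(I,J)$ and $(I',J')$
with $y\in J\cap J'$. They are adjacent, the first is in $E$, and the
second is not. So $(I,J)\in\partial E$. It follows that
$M(I)-M(I')\le b(I)/|I|$, and therefore
$$0\le\log\frac{M(I)}{M(I')}\le\frac{M(I)-M(I')}{M(I')}
\le\frac{m\,b(I)}{n(I')}.$$
Only $O(n(I'))$ edges of $E$ join these two horocycles, so together
they contribute $O(b(I))$ to the sum. Each $I$ has boundedly many
neighbors, and $\sum_I b(I)=\#\partial E$. \qed

\subsection{The range of heights along a vertical segment}

\head{Notation.} Fix a $(\kappa,C)$ quasi-isometry $\phi:X\to X'$. The
numbers $m$ and $\lambda$ now refer to $X$. Put $u=h\circ\phi$, and for
a finite set $S\subset X$ put $\osc(S)=\max_Su-\min_Su$. For each edge
$e$ of $X$ choose a path $\phi(e)$ of length at most $D=\kappa+C$
between the images of its ends. Then paths in $X$ have images which are
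paths in $X'$. Since degrees are bounded, $\phi$ is $O(1)$-to-one and
each edge of $X'$ lies on $O(1)$ of the paths $\phi(e)$.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $B\subset X$ be a box of size $L$ and let $k\ge\sqrt L$. With
probability $1-O(1/k)$, a random fork in $B$ satisfies
$$\osc(\gamma_1\cup\gamma_2)\le\lambda(L+k).$$
In particular the same bound holds for a random vertical segment.
\end{lemma}

\head{Proof.} Let $E$ be the set of vertices within $D$ of $\phi(B)$. A
vertex of $\partial E$ is within $D$ of $\phi(p)$ for some $p\in B$. It
is also adjacent to a vertex outside $E$, which is within $C$ of some
$\phi(p')$, and necessarily $p'\notin B$. As $d(p,p')=O(1)$, the vertex
$p$ is within $O(1)$ of $\partial B$. By (\ref{eq:box}),
\begin{equation}\label{eq:folner}
\#E\asymp Lm^L,\qquad \#\partial E=O(m^L).
\end{equation}

Take $w$ from Lemma~\ref{lem:fiber} and put $W=(h-w)\circ\phi$ on $B$.
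For each edge $e$ of $B$ the path $\phi(e)$ lies in $E$. Hence the sum
of $|W(p)-W(p')|$ over the edges $pp'$ of $B$ is $O(m^L)$. Let
$v(\gamma)$ be the same sum taken over the edges of a vertical segment
$\gamma$. A random segment uses each edge with probability at most
$m^{-L}$, so the expectation of $v(\gamma)$ is $O(1)$. Since
$u=w\circ\phi+W$ and a fork is connected,
$$\osc(\gamma_1\cup\gamma_2)\le\log\#E+v(\gamma_1)+v(\gamma_2).$$
We may assume that $k$ is large, and then
$\log\#E\le\lambda L+\log L+O(1)\le\lambda(L+k/2)$. By Markov's
inequality, $v(\gamma_1)+v(\gamma_2)>\lambda k/2$ with probability
$O(1/k)$. \qed

\begin{lemma}[Lower bound]\label{lem:lower}
Let $B\subset X$ be a box of size $L$ and let $\sqrt L\le k\le L$. With
probability $1-O(1/k)$, a random vertical segment of $B$ satisfies
$$\osc(\gamma)>\lambda(L-k).$$
\end{lemma}

\head{Proof.} Fix $\gamma(0)$ and put $r=\lambda(L-k)$. We count the
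possible vertices $a=\phi(\gamma(L))$ when $\osc(\gamma)\le r$. There
are $O(L^2)$ possibilities for the two heights $z_-=\min_\gamma u$ and
$z=h(a)\in[z_-,z_-+r]$. Fix them. The image of $\gamma$ has length
$O(L)$, and its heights are within $O(1)$ of $[z_-,z_-+r]$. By
Lemma~\ref{lem:distance}(a), $x(a)$ and $y(a)$ lie in fixed balls of
radii $O(Le^{z_-+r})$ and $O(Le^{-z_-})$. The two cells of $a$ have
diameters $e^z$ and $e^{-z}$, so there are
$$O(Le^{z_-+r-z})\cdot O(Le^{z-z_-})=O(L^2e^r)$$
choices for $a$. Thus only $O(L^4m^{L-k})$ of the $m^L$ equally likely
values of $\gamma(L)$ give $\osc(\gamma)\le r$. Finally,
$L^4m^{-k}\le k^8m^{-k}=O(1/k)$. \qed

\subsection{Pairs of points in the top of a box}

Let $C_1,c_1>0$ be constants, to be fixed in the next proposition. We
call a pair of vertices $(a,b)$ of $X'$ a \emph{$y$-pair of size $L$}
if
$$|h(a)-h(b)|+\xi(a,b)\le C_1\sqrt L\qquad\text{and}\qquad
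\eta(a,b)\ge c_1L.$$
Informally, $a$ and $b$ are far apart but close to a common
$y$-horocycle. We define \emph{$x$-pairs} by exchanging $\xi$ and
$\eta$. The flip exchanges the two kinds.

\begin{proposition}\label{prop:pairs}
For suitable $C_1$ and $c_1$ the following holds. If $p_1,p_2$ are
independent random vertices in the top of a box of size $L$, then with
probability $1-O(L^{-1/2})$ the pair $(\phi(p_1),\phi(p_2))$ is an
$x$-pair or a $y$-pair of size $L$.
\end{proposition}

\head{Proof.} We may assume that $L$ is large. Put
$k=\lceil\sqrt L\rceil$ and regard $p_1,p_2$ as the tips of a random
fork. With probability $1-O(1/k)$ we have, for $i=1,2$,
\begin{itemize}
\item[(a)] $\osc(\gamma_1\cup\gamma_2)\le\lambda(L+k)$;
\item[(b)] $\osc(\gamma_i)>\lambda(L-k)$;
\item[(c)] $\osc(\gamma_i|_{[0,L-2k]})$ and $\osc(\gamma_i|_{[2k,L]})$
are at most $\lambda(L-k)$;
\item[(d)] $d(p_1,p_2)\ge c_2L$.
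\end{itemize}
Here (a) and (b) are Lemmas~\ref{lem:upper} and~\ref{lem:lower}, and
(c) is Lemma~\ref{lem:upper} for boxes of size $L-2k$. For (d), choose
$c_2>0$ so that balls of radius $c_2L$ have at most $m^{L/2}$ vertices.

Choose a time at which $u\circ\gamma_i$ is largest and a time at which
it is smallest. By (b) and (c), the earlier of the two is less than
$2k$ and the later is greater than $L-2k$. Put $\sigma_i=1$ if the
maximum comes later, and $\sigma_i=-1$ otherwise. Since $u$ is
Lipschitz and $\osc(\gamma_i)=\lambda L+O(k)$,
$$\sigma_iu(p_i)=\max_{\gamma_i}(\sigma_iu)+O(k),\qquad
u(p_i)=u(\gamma_i(0))+\sigma_i\lambda L+O(k).$$
If $\sigma_1\ne\sigma_2$ then $|u(p_1)-u(p_2)|=2\lambda L+O(k)$, which
contradicts (a). So the signs agree.

Suppose that both are $1$, and let $a=\phi(p_1)$ and $b=\phi(p_2)$.
Then $|h(a)-h(b)|=O(k)$. The image of the fork is a path of length
$O(L)$ from $a$ to $b$ which stays below height $h(a)+O(k)$, so
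$\xi(a,b)=O(k)$ by Lemma~\ref{lem:distance}(a). Now (d) and
Lemma~\ref{lem:distance}(b) give $\eta(a,b)\ge c_1L$ for a constant
$c_1>0$. Thus $(a,b)$ is a $y$-pair. If both signs are $-1$, the same
argument gives an $x$-pair. \qed

\section{Proof of Theorem \ref{thm:main}}

\subsection{Following a pair through all scales}

Write $\Lambda(a,b)=\log|y(a)-y(b)|$. For a $y$-pair,
\begin{equation}\label{eq:Lambda}
\Lambda(a,b)=\eta(a,b)-h(a).
\end{equation}
This number hardly changes if $a$ and $b$ move by much less than the
size of the pair.

\begin{lemma}\label{lem:stable}
The following holds for all sufficiently large $j$. Let $(a,b)$ be a
$y$-pair of size $j^4$, and let $(a',b')$ be an $x$-pair or a $y$-pair
of size at most $(j+1)^4$. Suppose that $d(a,a')$ and $d(b,b')$ are at
most $15Dj^3$. Then $(a',b')$ is a $y$-pair of that size, and
$|\Lambda(a',b')-\Lambda(a,b)|\le2^{-j}$.
\end{lemma}

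\head{Proof.} We have $h(b)=h(a)+O(j^2)$, so
Lemma~\ref{lem:distance}(b) gives
$$|y(a)-y(a')|+|y(b)-y(b')|\le e^{-h(a)+O(j^3)}
\le e^{-c_1j^4+O(j^3)}\,|y(a)-y(b)|.$$
This proves the bound on $\Lambda$ for large $j$. Since
$h(a')=h(a)+O(j^3)$, we also get
$\eta(a',b')\ge c_1j^4-O(j^3)>C_1(j+1)^2$. So $(a',b')$ is not an
$x$-pair of the given size. \qed

\begin{proposition}\label{prop:levels}
If $p,p'\in X$ have the same height, then $|u(p)-u(p')|=O(1)$.
\end{proposition}

\head{Proof.} Suppose first that $p=(I,J)$ and $p'=(I',J)$ lie on the
same $x$-horocycle. Choose $y_1,y_2\in J$ independently at random. For
$j\ge1$ put $z_j=h(p)+\lambda j^4$ and
$$P_j=\big(\phi[x(p),y_1,z_j],\ \phi[x(p),y_2,z_j]\big).$$
Define $P'_j$ in the same way with $x(p')$ in place of $x(p)$. Each of
these pairs is the image of two independent random vertices in the top
of a box of size $j^4$. By Proposition~\ref{prop:pairs}, it fails to be
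an $x$-pair or a $y$-pair of size $j^4$ with probability $O(j^{-2})$.
Choose a constant $j_0$ so that these probabilities, summed over both
sequences and all $j\ge j_0$, total less than $1$, and so that
Lemma~\ref{lem:stable} holds for $j\ge j_0$. We can then fix $y_1,y_2$
for which no pair with $j\ge j_0$ fails.

Take $n\ge j_0$ with $e^{z_n}\ge|x(p)-x(p')|$. The vertices
$[x(p),y_i,z_n]$ and $[x(p'),y_i,z_n]$ are then equal or adjacent. Also
$|(j\pm1)^4-j^4|\le15j^3$. So consecutive terms of the sequence
$$P_{j_0},\ P_{j_0+1},\ \dots,\ P_n,\ P'_n,\ \dots,\ P'_{j_0+1},\
P'_{j_0}$$
satisfy the distance hypothesis of Lemma~\ref{lem:stable}. Composing
$\phi$ with the flip does not change $|u(p)-u(p')|$, so we may assume
that the first term is a $y$-pair. By the lemma every term is a
$y$-pair, and
$$|\Lambda(P_{j_0})-\Lambda(P'_{j_0})|\le2\sum_{j\ge1}2^{-j}=2.$$
Both vertices of $P_{j_0}$ are within $Dj_0^4=O(1)$ of $\phi(p)$. Hence
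$\Lambda(P_{j_0})=-u(p)+O(1)$, by (\ref{eq:Lambda}) and
Lemma~\ref{lem:distance}(b). Likewise $\Lambda(P'_{j_0})=-u(p')+O(1)$.
This proves the claim for $x$-horocycles.

Precomposing $\phi$ with the flip gives the claim for $y$-horocycles.
In general, we compare $(I,J)$ with $(I',J')$ by way of $(I',J)$. \qed

\subsection{Completing the proof of Theorem \ref{thm:main}}
\label{sec:complete}

\head{The map on heights.} Put $q(z)=u([0,0,z])$. Then
$|q(z)-q(z')|=O(1+|z-z'|)$, and by Proposition~\ref{prop:levels},
$u([x,y,z])=q(z)+O(1)$ for all $x,y,z$. Let $\bar\phi$ be a
quasi-inverse of $\phi$; we mark the objects attached to it with a bar.
The maps $q$ and $\bar q$ are inverse to each other up to $O(1)$, so
$1+|q(z)-q(z')|\asymp1+|z-z'|$.

If $T$ is a large constant, the increment $q(z+T)-q(z)$ is large in
absolute value. When $z$ moves by at most $1$, this increment changes
by a bounded amount independent of $T$. Its sign is therefore constant.
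After composing $\phi$ with the flip if necessary, we have
\begin{equation}\label{eq:increasing}
q(z+T)\ge q(z)+1\qquad\text{for all }z.
\end{equation}
The same holds for $\bar q$, since it is a coarse inverse of $q$.

\head{The boundary maps.} Fix $x,y\in K$ and let
$a_t=\phi[x,y,\lambda t]$ for $t\in\Z$. By
Lemma~\ref{lem:distance}(a), $|x(a_t)-x(a_{t-1})|=O(e^{q(\lambda t)})$.
By (\ref{eq:increasing}) these bounds decay geometrically as
$t\to-\infty$. Hence $x(a_t)$ converges to a point $f(x)$, and
$|x(a_t)-f(x)|=O(e^{q(\lambda t)})$ for every $t$. The limit does not
depend on $y$, because $[x,y,z]$ and $[x,y',z]$ are equal or adjacent
when $z$ is sufficiently negative. Letting $t\to+\infty$, we obtain in
the same way a point $g(y)$ with $|y(a_t)-g(y)|=O(e^{-q(\lambda t)})$.
By Lemma~\ref{lem:distance}(b),
\begin{equation}\label{eq:product}
d\big(\phi[x,y,z],\,[f(x),g(y),q(z)]\big)=O(1).
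\end{equation}
Applying this to vertices at bounded distance from each other, we get
\begin{equation}\label{eq:modulus}
\begin{aligned}
|x-x'|\le e^{z}&\quad\Longrightarrow\quad|f(x)-f(x')|=O(e^{q(z)}),\\
|y-y'|\le e^{-z}&\quad\Longrightarrow\quad|g(y)-g(y')|=O(e^{-q(z)}).
\end{aligned}
\end{equation}

\head{The slope.} Take a box with bottom at height $z$ and top at
height $z'$. Its bottom has $e^{z'-z}$ vertices. By (\ref{eq:product})
and (\ref{eq:modulus}), their images lie within $O(1)$ of a set of
$O(e^{q(z')-q(z)})$ vertices. Thus $q(z')-q(z)\ge z'-z-O(1)$, and this
extends to all real $z\le z'$. The same inequality for $\bar q$ gives
the opposite bound. Therefore $q(z)=z+c+O(1)$ with $c=q(0)$, and
(\ref{eq:product}) becomes (i).

By (\ref{eq:modulus}), $f$ and $g$ are Lipschitz with constants
$O(e^c)$ and $O(e^{-c})$. Likewise $\bar f$ and $\bar g$ are Lipschitz
with constants $O(e^{-c})$ and $O(e^c)$. The vertices $[x,y,z]$ and
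$[\bar ff(x),\bar gg(y),z]$ stay at bounded distance for all $z$, so
$\bar ff$ and $\bar gg$ are the identity. By symmetry so are $f\bar f$
and $g\bar g$. This proves (ii), and with it Theorem~\ref{thm:main}.
\qed

\head{Proof of Corollary \ref{cor:boxes}.} In the Lie group case,
multiplying all three coordinates by $n$ is a homothety from $X(n)$ to
$\Sol$. In the graph case our height is $\log n$ times that of $X(n)$.
Let $\hat\phi$ be the standard map given by Theorem~\ref{thm:main},
followed by the flip if one was used. (In the graph case we choose
coordinates for each point.) Then (i) and (iii) hold and $q$ is affine.
Vertical geodesics minimize distance, so the quasi-isometry
inequalities along one of them give the bounds on the slope. \qed

\section{Proofs of the rigidity theorems}\label{sec:groups}

\subsection{Classifying lamplighter groups}

The next lemma and its proof are due to Cooper \cite[Appendix]{FM1};
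see also \cite{CP}.

\begin{lemma}\label{lem:cooper}
If there is a bilipschitz bijection $f:\Q_m\to\Q_n$, then $m$ and $n$
are powers of a common integer.
\end{lemma}

\head{Proof.} Constants may depend on $f$ here. For a cell $I$, both
the diameter of $f(I)$ and its distance to its complement are
comparable to $|I|$. So $f(I)$ is a union of $a(I)=O(1)$ cells of a
common diameter $n^{k(I)}\asymp|I|$. The ratio $r(I)=\mu(f(I))/|I|$ is
bounded and is the average of its values on the children of $I$.
Moreover the quotients $r(I')/r(I)$, with $I'$ a child of $I$, take
only finitely many values.

If $r(I)$ is close enough to $\sup r$, it follows that no child of $I$
has a larger ratio, and hence that all have the same ratio. By
induction $r$ is constant on the cells inside $I$. Two of these cells
have different diameters and the same value of $a$. Comparing them
gives $m^i=n^j$ with $i,j>0$, and unique factorization finishes the
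proof. \qed

\head{Proof of Theorem \ref{thm:classification}.} Necessity follows
from Theorem~\ref{thm:main} and Lemma~\ref{lem:cooper}. Conversely,
grouping digits in blocks of length $s$ is a bilipschitz bijection
$\Q_d\to\Q_{d^s}$. It gives a standard map, and so a quasi-isometry,
from $\DL(d,d)$ to $\DL(d^s,d^s)$. \qed

\subsection{The actions on the boundary}

In \cite[\S7]{EFW1} the other two theorems are deduced, following Farb
and Mosher, from conjugation theorems for uniform groups of
quasisimilarities of $\R$ \cite[Theorem 3.2]{FM2} and of $\Q_m$
\cite{MSW}. Our groups are amenable, which lets us prove the cases we
need directly. For related uses of amenability, see \cite{DX} and
\cite{O}.

Let $\G$ be a finitely generated group, and let $\theta:\G\to X$ be a
quasi-isometry to a model space, with quasi-inverse $\bar\theta$.
Constants may now depend on these data. The argument for
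(\ref{eq:folner}), applied to $\bar\theta$, produces F\o lner sets in
$\G$. So $\G$ is amenable.

The maps $\phi_\alpha(p)=\theta(\alpha\bar\theta(p))$, for
$\alpha\in\G$, are quasi-isometries of $X$ with uniform constants, and
$\phi_{\alpha\beta}$ is within $O(1)$ of $\phi_\alpha\phi_\beta$. The
elements for which Theorem~\ref{thm:main} needs no flip form a subgroup
of index at most $2$, and we replace $\G$ by it. The theorem gives
$f_\alpha$, $g_\alpha$ and $c_\alpha$ with
$$f_{\alpha\beta}=f_\alpha f_\beta,\qquad
g_{\alpha\beta}=g_\alpha g_\beta,\qquad
c_{\alpha\beta}=c_\alpha+c_\beta+O(1).$$
Fix a right invariant mean on $\G$ and put
$\chi(\beta)=\mean_\alpha(c_{\alpha\beta}-c_\alpha)$. Then
$\chi:\G\to\R$ is a homomorphism and $\chi(\beta)=c_\beta+O(1)$. Thus
\begin{equation}\label{eq:uniform}
|f_\alpha(x)-f_\alpha(x')|\asymp e^{\chi(\alpha)}|x-x'|,\qquad
|g_\alpha(y)-g_\alpha(y')|\asymp e^{-\chi(\alpha)}|y-y'|.
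\end{equation}
The map
\begin{equation}\label{eq:orbit}
\G\to X,\qquad\alpha\mapsto[f_\alpha(0),g_\alpha(0),\chi(\alpha)]
\end{equation}
is at bounded distance from $\theta$, so it is a quasi-isometry. In
particular $\chi\ne0$.

\head{Proof of Theorem \ref{thm:sol}.} Here $K=\R$. Define
$$\rho(x,x')=\mean_\alpha\ e^{-\chi(\alpha)}|f_\alpha(x)-f_\alpha(x')|.$$
By (\ref{eq:uniform}) and right invariance,
\begin{equation}\label{eq:rho}
\rho(x,x')\asymp|x-x'|,\qquad
\rho(f_\beta(x),f_\beta(x'))=e^{\chi(\beta)}\rho(x,x').
\end{equation}
Each $f_\alpha$ is monotone, so $\rho(x,x'')=\rho(x,x')+\rho(x',x'')$
whenever $x<x'<x''$. Hence $\rho(x,x')=|\Phi(x)-\Phi(x')|$ for a
bilipschitz homeomorphism $\Phi$ of $\R$ fixing $0$, and
$\Phi f_\beta\Phi^{-1}(x)=\pm e^{\chi(\beta)}x+x_\beta$. In the same
way we find $\Psi$ with
$\Psi g_\beta\Psi^{-1}(y)=\pm e^{-\chi(\beta)}y+y_\beta$.

Pass to the subgroup of finite index on which both signs are positive.
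Then $\beta\mapsto(x_\beta,y_\beta,\chi(\beta))$ is a homomorphism to
$\Sol$. It is a quasi-isometry, since up to bounded error it is
(\ref{eq:orbit}) followed by the standard map given by $\Phi$ and
$\Psi$. So its kernel $N$ is finite and its image is a cocompact
lattice.

To remove $N$ we use two classical facts \cite[Chapters III and IV]{R}:
lattices in simply connected solvable Lie groups are polycyclic, and
polycyclic groups are virtually torsion free. The centralizer of $N$
has finite index in $\G$. It has a finite central subgroup with
polycyclic quotient, so it is polycyclic. A torsion free subgroup of
finite index in it embeds in $\Sol$ as a lattice. \qed

\head{Proof of Theorem \ref{thm:lamplighter}.} Here $K=\Q_m$, with $m$
the order of $F$. Define $\rho$ as above, with the supremum over
$\alpha$ in place of the mean. It is an ultrametric satisfying
(\ref{eq:rho}).

We first show that $\chi(\G)$ is discrete. If $\chi(\beta)<0$, then
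$f_\beta$ is a contraction for $\rho$ and has a fixed point $x_0$. Take
$x\ne x_0$ and put $r=\rho(x,x_0)$. The points $f_\beta^i(x)$ with
$0\le i\le1/|\chi(\beta)|$ have distinct distances from $x_0$, all in
$[r/e,r]$. By the ultrametric inequality they are $r/e$-separated. A
ball of radius $r$ contains only $O(1)$ such points, so $|\chi(\beta)|$
is bounded below. Thus $\chi(\G)=\tau\Z$ for some $\tau>0$.

Let $\mathcal T$ be the tree whose vertices on level $k\in\Z$ are the
closed $\rho$-balls of radius $e^{k\tau}$. The parent of a vertex is
the ball on the next level that contains it. This tree is locally
finite, and $\G$ acts on it, permuting the levels transitively. Since
(\ref{eq:orbit}) is coarsely onto, for every $x$ there is an $\alpha$
with $|\chi(\alpha)|$ and $\rho(x,f_\alpha(0))$ both $O(1)$. So every
vertex on level $0$ is within bounded distance of one fixed orbit, and
there are only finitely many orbits of vertices.

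The parent map is onto and commutes with $\G$, so it induces a
bijection of this finite set of orbits. Two vertices on the same level
have a common ancestor, and therefore lie in the same orbit. Hence $\G$
is transitive on the vertices, and they all have the same number $d$ of
children. A $\rho$-ball of radius $r$ has measure comparable to $r$, so
$d^k\asymp e^{k\tau}$ for all $k\ge0$. Thus $d=e^\tau$.

We can now identify $\mathcal T$ with the tree of cells of $\Q_d$, with
level $k$ corresponding to diameter $d^k$. This gives a bilipschitz
bijection $\Phi:\Q_m\to\Q_d$ such that $\Phi f_\beta\Phi^{-1}$ permutes
the cells and multiplies their diameters by $e^{\chi(\beta)}$. The same
argument for the maps $g_\beta$ gives $\Psi:\Q_m\to\Q_d$, with the same
$d=e^\tau$ and the factor $e^{-\chi(\beta)}$. So $\G$ acts on
$\DL(d,d)$ by graph automorphisms. Up to bounded error, an orbit map is
(\ref{eq:orbit}) followed by the standard map given by $\Phi$ and
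$\Psi$. It is therefore a quasi-isometry, and the action is proper and
cocompact. By Lemma~\ref{lem:cooper}, $d$ and $m$ are powers of a
common integer. \qed

\begin{thebibliography}{EFW2}

\bibitem[CP]{CP}
Cooper, Daryl; Pignataro, Thea. On the shape of Cantor sets.
{\it J. Differential Geom.} 28 (1988), 203--221.

\bibitem[CT]{CT}
Cornulier, Yves; Tessera, Romain. On the vanishing of reduced
1-cohomology for Banach representations. {\it Ann. Inst. Fourier} 70
(2020).

\bibitem[DX]{DX}
Dymarz, Tullia; Xie, Xiangdong. Day's fixed point theorem, group
cohomology and quasi-isometric rigidity. arXiv:1502.00710.

\bibitem[EFW1]{EFW1}
Eskin, Alex; Fisher, David; Whyte, Kevin. Coarse differentiation of
quasi-isometries I: Spaces not quasi-isometric to Cayley graphs.
{\it Ann. of Math.} 176 (2012), 221--260. arXiv:math/0607207.

\bibitem[EFW2]{EFW2}
Eskin, Alex; Fisher, David; Whyte, Kevin. Coarse differentiation of
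quasi-isometries II: Rigidity for Sol and lamplighter groups.
{\it Ann. of Math.} 177 (2013), 869--910. arXiv:0706.0940.

\bibitem[FM1]{FM1}
Farb, Benson; Mosher, Lee. A rigidity theorem for the solvable
Baumslag--Solitar groups. With an appendix by Daryl Cooper.
{\it Invent. Math.} 131 (1998), 419--451.

\bibitem[FM2]{FM2}
Farb, Benson; Mosher, Lee. Quasi-isometric rigidity for the solvable
Baumslag--Solitar groups, II. {\it Invent. Math.} 137 (1999), 613--649.

\bibitem[FM3]{FM3}
Farb, Benson; Mosher, Lee. Problems on the geometry of finitely
generated solvable groups. {\it Contemp. Math.} 262 (2000), 121--134.

\bibitem[Fe]{Fe}
Ferragut, Tom. Geometric rigidity of quasi-isometries in horospherical
products. arXiv:2211.04093.

\bibitem[MSW]{MSW}
Mosher, Lee; Sageev, Michah; Whyte, Kevin. Quasi-actions on trees I.
Bounded valence. {\it Ann. of Math.} 158 (2003), 115--164.

\bibitem[O]{O}
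OpenAI. Quasi-isometric recognition of virtually polycyclic groups.
Preprint, September 24, 2026, \texttt{github.com/openai/math}.

\bibitem[P]{P}
Peng, Irine. Coarse differentiation and quasi-isometries of a class of
solvable Lie groups II. {\it Geom. Topol.} 15 (2011), 1927--1981.

\bibitem[R]{R}
Raghunathan, M. S. {\it Discrete subgroups of Lie groups.}
Springer-Verlag, 1972.

\bibitem[Sh]{Sh}
Shalom, Yehuda. Harmonic analysis, cohomology, and the large-scale
geometry of amenable groups. {\it Acta Math.} 192 (2004), 119--185.

\bibitem[Wo]{Wo}
Woess, Wolfgang. Lamplighters, Diestel--Leader graphs, random walks,
and harmonic functions. {\it Combin. Probab. Comput.} 14 (2005),
415--433.

\end{thebibliography}
\end{document}
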